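\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}

\title{Uniqueness of cylindrical tangent flows\\ for the parabolic Bernoulli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness of tangent flows at the cylindrical singularities of the parabolic Bernoulli problem, in every dimension and with no assumption on the blow-up rate. The models are the products of a Euclidean space with a shrinking ball or a shrinking hole. If one blow-up is such a cylinder, then the whole rescaled flow converges to it, with the same axis, at the rate $1/|\log(-t)|$. We compute the leading correction, and we show that the singular points of each cylindrical type lie locally on a $C^1$ submanifold. We also prove uniqueness at every smooth compactly supported self-shrinker. The main tool is a \L ojasiewicz inequality, whose nondegeneracy comes from the monotonicity of a product of two Kummer functions.
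\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The parabolic Bernoulli problem
\begin{equation}\tag{B}\label{B}
u_t=\Delta u\quad\text{in }\{u>0\},\qquad |\nabla u|=1\quad\text{on }\partial\{u>0\}
\end{equation}
models flame fronts in the limit of high activation energy \cite{CV}. Its solutions become singular in finite time: the positivity set can vanish or pinch off, and a hole in it can close. One-dimensional and radial singularities were analyzed in \cite{HH,GHV}, and the stability of radial self-similar solutions in \cite{BHS,BHL}. Without symmetry, the monotonicity formula of Weiss \cite{W99,W03} shows that blow-ups are self-similar, but it allows different sequences of scales to give different blow-ups.

We call a continuous function $u\ge0$ a \emph{classical solution} if it is caloric in $\{u>0\}$ and if, near each point of $\partial\{u>0\}$, it is the positive part of a smooth function $\tilde u$ with $|\nabla\tilde u|=1$ on $\{\tilde u=0\}$. All solutions below are defined for $x\in\RR^n$ and satisfy $|\nabla u|\le L$. For a classical solution on $[-T,0)\times\RR^n$, the rescaled flow centered at $(0,x_0)$ is
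\[
v^{x_0}(s,y)=e^{s/2}u(-e^{-s},x_0+e^{-s/2}y),\qquad v:=v^0 .
\]
It solves
\[
v_s=\LL v:=\Delta v-\tfrac12y\cdot\nabla v+\tfrac12v\quad\text{in }\{v>0\},
\]
with the same free boundary condition. A stationary solution $\phi$ is called a \emph{profile}. If $v(s_j,\cdot)\to\phi$ locally uniformly for some $s_j\to\infty$, the self-shrinker $\sqrt{-t}\,\phi(x/\sqrt{-t})$ is a \emph{tangent flow}.

Liu, Munoz and Zhao \cite{LMZ} constructed tangent flows under the Type I bound $|D^2u|\le C/\sqrt{-t}$ and classified the radial profiles. Under the same bound they proved that the tangent flow is unique when one profile is the ball or the annulus \cite[Theorem 1.7]{LMZ}. Their argument uses that these two profiles are compact and have no Jacobi fields. Both properties fail for the models of neck pinches, and of extinction or focusing along a curve or a surface. These models are the subject of this paper. We write $y=(\xi,z)\in\RR^k\times\RR^m$, $k+m=n$, and $r=|\xi|$.

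\begin{defn}
A \emph{round cylinder} is, up to a rotation, one of the profiles
\[
\phi(\xi,z)=c\,M\big(-\tfrac12,\tfrac k2,\tfrac{r^2}4\big)_+\quad(1\le k\le n),\qquad
\phi(\xi,z)=c\,U\big(-\tfrac12,\tfrac k2,\tfrac{r^2}4\big)_+\quad(2\le k\le n),
\]
where $M,U$ are Kummer's functions and $c>0$ is fixed by the Bernoulli condition. Its \emph{axis} is $\{0\}\times\RR^m$.
\end{defn}

The positivity set is $D=\Omega\times\RR^m$, where $\Omega\subset\RR^k$ is a ball in the first case and the exterior of a ball in the second; see \cite[Theorem 1.3 and Lemma 4.1]{LMZ}. For instance, the solutions of \cite{GHV} that become extinct on a sphere have tangent flows of the first kind with $k=1$ \cite[Example 2.4]{LMZ}. Let $\rho=(4\pi)^{-n/2}e^{-|y|^2/4}$, and let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and inner product of $L^2(\rho\,dy)$. We also write $\rho$ for the normalized Gaussians on $\RR^k$ and $\RR^m$.

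\begin{theorem}[Uniqueness of tangent flows]\label{thm:unique}
Suppose that $v(s_j,\cdot)\to\phi$ locally uniformly for some $s_j\to\infty$, where $\phi$ is either
\begin{enumerate}
\item[(i)] a round cylinder, or
\item[(ii)] any nonzero classical profile with compact support.
\end{enumerate}
Then $v(s,\cdot)\to\phi$ locally uniformly as $s\to\infty$. In case \textup{(i)}, $\|v(s)-\phi\|\le C/s$ for large $s$.
\end{theorem}

No Type I bound is assumed, and the hypothesis says nothing about the free boundary of $v$. Case (ii) contains \cite[Theorem 1.7]{LMZ}. To describe the term of order $1/s$, set
\[
h=\tfrac12(\phi-r\phi'),\qquad p_A(z)=z\cdot Az-2\tr A
\]
for a round cylinder $\phi$ and a symmetric $m\times m$ matrix $A$.

\begin{theorem}[Leading asymptotics]\label{thm:normal}
In case \textup{(i)} there is an orthogonal projection $\Pi$ of $\RR^m$, possibly zero, such that
\[
s\,\big(v(s,\cdot)-\phi\big)\longrightarrow c_\phi\,h\,p_\Pi\quad\text{in }C^\infty_{\rm loc}(D),\qquad
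c_\phi=\frac{\int_\Omega h^2\rho}{\int_\Omega(2-k+\frac12r^2)h^2\rho}\in\big(\tfrac12,1\big).
\]
\end{theorem}

Our estimates are uniform in the center, which gives information on the singular set. For a round cylinder $\phi$, let $S_\phi$ be the set of $x\in\RR^n$ such that $v^x$ converges to a rotation of $\phi$.

\begin{theorem}[Structure of the cylindrical singular set]\label{thm:set}
Near each of its points $x_0$, the set $S_\phi$ is contained in an $m$-dimensional $C^1$ submanifold whose tangent space at $x_0$ is the axis of the tangent flow. Every limit of directions $(x-x_0)/|x-x_0|$, as $x\to x_0$ in $S_\phi$, lies in the kernel of the projection $\Pi$ at $x_0$. In particular, $x_0$ is isolated in $S_\phi$ if $m=0$ or $\Pi$ is the identity.
\end{theorem}

For mean curvature flow, uniqueness of compact tangent flows is due to Schulze \cite{Sch}, and uniqueness of cylindrical ones to Colding and Minicozzi \cite{CM15}. Other proofs of the latter are in \cite{Zhu,Gh25,BL}, and \cite{Gh26} treats flows that meet a fixed wall orthogonally. Counterparts of Theorems \ref{thm:normal} and \ref{thm:set} for that flow can be found in \cite{SX} and \cite{CM16,SWX}. We know of no earlier result of this kind for cylindrical singularities of \eqref{B}.

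We do not settle the question, raised in \cite{LMZ}, whether the ball is the only convex compactly supported profile. Case (ii) gives uniqueness of the tangent flow whatever the answer is. Cylinders over the annulus are not treated.

\subsection{Main ideas of the proofs}

Section \ref{sec:prelim} shows that locally uniform convergence to a classical solution implies convergence of the gradients and of the positivity sets. This replaces the Type I bound. The proof follows White's point-picking argument \cite{Wh}; a related flatness theorem for weak solutions is proved in \cite{AW}.

Sections \ref{sec:spec} and \ref{sec:graphs} study the energy near a cylinder. The proof in \cite{CM15} rests on Simons' identity, and we know no usable analogue of it for \eqref{B}. Instead we expand the energy to third order, as Zhu does in \cite{Zhu}. One must then determine the Jacobi fields and show that the cubic term is nondegenerate. The cross-sections are transcendental functions, but both facts follow in every dimension from the inequality
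\[
0<\frac{(\phi h)'}{h\,\phi'}\le1 .
\]

Section \ref{sec:loj} transfers the resulting \L ojasiewicz inequality to the flow by alternating an extension step and an improvement step, a scheme that goes back to \cite{CIM,CM15}. Here the extension step comes from H\"older continuity in time. A further difficulty is that $v$ may be small but positive far inside the zero set of $\phi$. This is invisible in the uniform norm but contributes to the energy, and we bound that contribution by the dissipation. The three theorems are proved in Section \ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

Constants depend on $n$, $L$ and the profile under consideration. For $Z=(t_0,x_0)$ we put $Q_r^-(Z)=(t_0-r^2,t_0]\times B_r(x_0)$.

\subsection{Energy and monotonicity formula}

By \cite[Lemma 2.1]{LMZ}, classical solutions satisfy
\begin{equation}\label{holder}
|u(t,x)-u(t',x)|\le C|t-t'|^{1/2},\qquad \int_{Q_r^-}u_t^2\le Cr^n .
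\end{equation}
In particular $u$ extends continuously to $t=0$. The Weiss energy is
\[
F(w)=\int_{\RR^n}\big(|\nabla w|^2+\chi_{\{w>0\}}-\tfrac12w^2\big)\rho .
\]
If $w$ varies with velocity $\dot w$ and its free boundary moves with outward normal velocity $V$, then
\begin{equation}\label{firstvar}
\dot F=-2\int_{\{w>0\}}\dot w\,(\LL w)\,\rho+\int_{\partial\{w>0\}}(1-|\nabla w|^2)\,V\rho .
\end{equation}
Applying this to $v$, with a cutoff that is removed using \eqref{holder}, gives Weiss's formula
\begin{equation}\label{mono}
F(v(s_1))-F(v(s_2))=2\int_{s_1}^{s_2}\|v_s\|^2\,ds .
\end{equation}
Hence $\Theta_u(Z,r):=F\big(r^{-1}u(t_0-r^2,x_0+r\,\cdot)\big)$ is nondecreasing in $r$. As $r\to0$, it tends to $\frac12$ at free boundary points of a classical solution, and to $0$ at interior points of its zero set.

We will often use that a $C$-Lipschitz function $w$ satisfies
\begin{equation}\label{interp}
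\min\{|w(y)|,1\}^{(n+2)/2}\le C\|w\|_{L^2(B_1(y))}\le Ce^{(|y|+1)^2/8}\|w\| .
\end{equation}
The same holds for functions on $D$, with $D\cap B_1(y)$ in place of $B_1(y)$.

\subsection{Local regularity}

Let $u$ be a classical solution on $(a,b]\times\RR^n$. At a free boundary point $Z=(t_0,x_0)$, we denote by $\nabla u(Z)$ the limit from the positive side. Let $r_u(Z)$ be the supremum of the radii $r\le\frac12\sqrt{t_0-a}$ such that
\[
|\nabla u-\nabla u(Z)|\le\eta_*\quad\text{in }\{u>0\}\cap Q_r^-(Z),
\]
where $\eta_*$ is the small constant fixed in the next proof. The function $r_u$ has a positive lower bound on each compact subset of the free boundary.

\begin{lemma}\label{lem:hodo}
Suppose that $0$ is a free boundary point, $e=\nabla u(0)$ and $r_u(0)\ge r$. Then
\[
|u(t,x)-(e\cdot x)_+|\le C(|x|^2+|t|)/r\quad\text{in }Q^-_{cr}(0),
\]
and $|\nabla u(0,x)-e|\le C|x|/r$ at the points of $B_{cr}$ where $u(0,x)>0$.
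\end{lemma}

\begin{proof}
Take $r=1$ and $e=e_n$, so that $\partial_nu\ge\frac12$ where $u>0$. By \eqref{holder} and the Lipschitz bound, for $|x'|<c$ and $-c^2<t\le0$ we have $u(t,x',\frac14)>\frac1{16}$ and $u(t,x',0)<\frac18$. The second inequality forces $u(t,x',-\frac14)=0$. So the level sets $\{u=p\}$, $0<p\le\frac1{16}$, and the free boundary $p=0$ are graphs $x_n=p+G(t,x',p)$, with $G$ smooth and $|\nabla G|\le C\eta_*$. In these variables \eqref{B} reads
\[
G_t-\Delta G=a^{ij}(\nabla G)\,G_{ij}\quad\text{for }p>0,\qquad G_p=\sqrt{1+|\nabla'G|^2}-1\quad\text{for }p=0,
\]
with $a^{ij}$ smooth and $a^{ij}(0)=0$. We apply the local estimates for the Neumann problem of the heat equation \cite[Chapter IV]{LSU}. If $\eta_*$ is small, both right-hand sides are absorbed. The $W^{2,1}_q$ estimate with $q>n+2$ then bounds $\nabla G$ in a H\"older space, and the Schauder estimate bounds $D^2G$ and $G_t$ on a smaller half-cylinder. Inverting the change of variables gives the lemma.
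\end{proof}

\begin{proposition}\label{prop:reg}
Let $u_j$ and $U$ be classical solutions on $(a,b]\times\RR^n$, with $U(t,\cdot)\not\equiv0$ for all $t$, and let $u_j\to U$ locally uniformly. If $Z_j\to Z\in(a,b]\times\RR^n$ and $u_j(Z_j)>0$, then $Z\in\overline{\{U>0\}}$ and $\nabla u_j(Z_j)\to\nabla U(Z)$.
\end{proposition}

\begin{proof}
{\bf Step 1. Convergence of the energy densities.}
The gradients converge in $\{U>0\}$ by interior estimates. Since $u_j$ is subcaloric, Caccioppoli's inequality shows that they tend to zero in $L^2_{\rm loc}$ of the interior of $\{U=0\}$. As they are bounded, $\nabla u_j\to\nabla U$ in $L^2_{\rm loc}$. By \eqref{holder}, $\partial_tu_j\rightharpoonup\partial_tU$ in $L^2_{\rm loc}$. For every classical solution and every test vector field $W$, the divergence theorem gives
\[
\int(|\nabla u|^2+\chi_{\{u>0\}})\divg W-2\,DW(\nabla u,\nabla u)-2u_t\,W\cdot\nabla u=0 .
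\]
Thus, if $\bar\chi$ is a weak-$*$ limit of $\chi_{\{u_j>0\}}$, the difference $\bar\chi-\chi_{\{U>0\}}$ depends only on $t$. It vanishes on the open set $\{U>0\}$, which meets every time slice, so it is zero. Therefore $\chi_{\{u_j>0\}}\to\chi_{\{U>0\}}$ in $L^1_{\rm loc}$.

{\bf Step 2. Limits of free boundary points.}
Let $Z_j'\to Z'$, where $Z_j'$ is a free boundary point of $u_j$. By monotonicity and Step 1, for small $r$,
\begin{equation}\label{dens}
\frac12\le\Theta_{u_j}(Z_j',r)\le\frac1r\int_r^{2r}\Theta_{u_j}(Z_j',r')\,dr'\longrightarrow\frac1r\int_r^{2r}\Theta_U(Z',r')\,dr' .
\end{equation}
Since $U(Z')=0$, letting $r\to0$ shows that $Z'$ is a free boundary point of $U$. Together with Step 1, this shows that $u_j$ vanishes on each compact subset of the interior of $\{U=0\}$ for large $j$. In particular $Z\in\overline{\{U>0\}}$.

{\bf Step 3. Conclusion when the scales $r_{u_j}$ are locally uniformly bounded below.}
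We may assume that $U(Z)=0$. Write $Z_j=(t_j,x_j)$. By Step 2 there are free boundary points $(t_j,x_j')\to Z$ of $u_j$; let $e_j$ be the gradient there. Lemma \ref{lem:hodo} gives $\nabla u_j(Z_j)-e_j\to0$ and
\[
u_j(t_j,x_j'+x)=(e_j\cdot x)_++O(|x|^2)
\]
uniformly in $j$. Passing to the limit in this expansion, we find $e_j\to\nabla U(Z)$.

{\bf Step 4. The lower bound.}
Suppose that $Z_j'\to Z'$ are free boundary points with $r_j:=r_{u_j}(Z_j')\to0$, and choose $\Lambda_j\to\infty$ with $\Lambda_jr_j\to0$. If $Q^-_{\Lambda_jr_j}(Z_j')$ contains a free boundary point of scale less than $r_j/2$, replace $Z_j'$ by it, and repeat. The process stops, and the final points still converge to $Z'$.

Translate $Z_j'$ to the origin and rescale parabolically by $r_j$. The resulting solutions $\hat u_j$ have scale $1$ at the origin, and scale at least $\frac12$ at all free boundary points in $Q^-_{\Lambda_j}(0)$. By \eqref{dens}, $\Theta_{\hat u_j}(0,r)\to\frac12$ for every $r$. So by \eqref{holder} and \eqref{mono}, a subsequence converges locally uniformly on $\{t\le0\}$ to a self-similar function. By Lemma \ref{lem:hodo} this function is $(e\cdot x)_+$ with $|e|=1$. Steps 1--3 now apply to $\hat u_j$, and show that $\nabla\hat u_j\to e$ uniformly on $\{\hat u_j>0\}\cap Q_2^-(0)$. Then the scale at the origin is at least $2$, a contradiction.
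\end{proof}

\section{Spectral analysis of the round cylinders}\label{sec:spec}

Let $\phi$ be one of the profiles in Theorem \ref{thm:unique}; in case (ii) we put $k=n$ and $m=0$. Let $\nu$ be the inner normal of $D=\{\phi>0\}$, and let $H=H^1(D,\rho\,dy)$. The linearized problem \cite{BHL} consists of $\LL$ with the boundary condition $f_\nu=\phi_{\nu\nu}f$. Its form is
\[
Q(f,\psi)=\int_D\big(\nabla f\cdot\nabla\psi-\tfrac12f\psi\big)\rho+\int_{\partial D}\phi_{\nu\nu}f\psi\,\rho .
\]
By the standard bound $\||y|f\|\le C\|f\|_H$, the embedding of $H$ in $L^2(\rho)$ is compact, and so is the trace map. Hence $Q$ has a finite-dimensional kernel $\KK$. Moreover, on any closed complement $H'$ of $\KK$ in $H$,
\begin{equation}\label{fred}
\|g\|_H\le C\|Q(g,\cdot)\|_{H^*}\qquad(g\in H').
\end{equation}

In the rest of this section $\phi$ is a round cylinder. The equation $\LL\phi=0$ gives
\[
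h=-\Delta\phi,\qquad h'=-\tfrac12r\phi'',\qquad \LL h=h,\qquad \LL\,\partial_i\phi=\tfrac12\partial_i\phi .
\]
We define
\[
\theta=\frac{(\phi h)'}{h\phi'}=1+\frac{\phi h'}{h\phi'},\qquad \varpi=r^{k-1}e^{-r^2/4}.
\]

\begin{lemma}\label{lem:theta}
We have $0<\theta<1$ in $\Omega\setminus\{0\}$ and $\theta=1$ on $\partial\Omega$. Moreover,
\begin{equation}\label{moment}
\int_\Omega\big(k-\tfrac12r^2\big)h^2\rho=\int_\Omega\theta^2h^2\rho .
\end{equation}
\end{lemma}

\begin{proof}
For the ball, all nonconstant Taylor coefficients of $M(-\frac12,\frac k2,\cdot)$ are negative. Hence $\phi'<0$, $h>0$ and $h'>0$ for $r>0$. For the exterior profile, the differentiation formulas in \cite[\S13.3]{DLMF} give $\phi'>0$ and
\[
h=-c\,\tfrac{k-1}4\,U\big(\tfrac12,\tfrac k2,\tfrac{r^2}4\big).
\]
The integral representation \cite[(13.4.4)]{DLMF} then shows that $h<0$ and $h'>0$. In both cases $h\phi'<0<h'$, so $\theta<1$ where $\phi>0$.

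The equations for $\phi$ and $h$ give
\begin{equation}\label{product}
\big(\varpi(\phi h)'\big)'=2\varpi\,\phi'h' .
\end{equation}
For the ball, the right-hand side is negative and $\varpi(\phi h)'$ vanishes at $r=0$. For the exterior profile, the right-hand side is positive and $\varpi(\phi h)'$ tends to $0$ at infinity. In both cases $(\phi h)'<0$, that is, $\theta>0$.

Using $r\phi'=\phi-2h$ and $r\phi''=-2h'$, we compute $(rh/\phi')'=(\phi h)'/(\phi')^2$. Since $\varpi rh^2\theta$ is the product of $\varpi(\phi h)'$ and $rh/\phi'$, \eqref{product} yields
\[
(\varpi rh^2\theta)'=\varpi\,(2rhh'+\theta^2h^2).
\]
Subtracting this from $(\varpi rh^2)'$, we obtain
\[
\big(\varpi rh^2(1-\theta)\big)'=\varpi h^2\big(k-\tfrac12r^2-\theta^2\big).
\]
The function in parentheses on the left vanishes at both ends of the radial interval, which proves \eqref{moment}.
\end{proof}

We set
\[
\kappa=\int_\Omega(2-\theta^2)h^2\rho>0 .
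\]
By Lemma \ref{lem:theta}, $c_\phi=\kappa^{-1}\int_\Omega h^2\rho$, and this number lies in $(\frac12,1)$.

\begin{proposition}\label{prop:kernel}
The kernel is $\KK=\{hp_A\}\oplus\KK_{\rm rot}$, where $A$ ranges over the symmetric $m\times m$ matrices and $\KK_{\rm rot}$ is spanned by the rotation fields $z_j\partial_i\phi$, $i\le k$, $j\le m$.
\end{proposition}

\begin{proof}
The Hermite polynomials of degree $d$ in $z$ are eigenfunctions of $\Delta_z-\frac12z\cdot\nabla_z$ with eigenvalue $-d/2$. So it suffices to show that on $\Omega$ the only nonnegative eigenvalues of $\LL$ are $1$, with eigenfunction $h$, and $\frac12$, with eigenfunctions $\partial_i\phi$. For the ball, compare \cite[Section 4.2]{BHL}.

Decompose into spherical harmonics of degree $\ell$; for $k=1$, the values $\ell=0,1$ mean even and odd functions. The boundary condition for a radial factor $f$ is $(f/\phi')'=0$. Put $q=\phi'/h$. Then
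\[
\frac{rq'}q=-\frac{2h'}{\phi'}-\frac{rh'}h=1-\theta ,
\]
so $q'=0$ on $\partial\Omega$. Hence $h$, $\phi'$ and $hq^2$ all satisfy the boundary condition. Having no zeros, $h$ and $\phi'$ are the ground states for $\ell=0$ and $\ell=1$.

Suppose that the second eigenvalue of some sector is nonnegative. A nonzero combination $f$ of the first two eigenfunctions vanishes on $\partial\Omega$, and $Q(f,f)\le0$, with equality only if $f$ is an eigenfunction. But for such $f$,
\[
Q(f,f)=\int_\Omega\phi^2|\nabla(f/\phi)|^2\rho .
\]
So $f$ is a multiple of $\phi$ and is an eigenfunction. This is impossible, because $\phi$ violates the boundary condition.

It remains to treat $\ell\ge2$, where $\ell(\ell+k-2)\ge2k$. On radial functions, $\LL h=h$ and $\LL\phi'=(\frac12+\frac{k-1}{r^2})\phi'$. Therefore
\[
\LL(hq^2)=2q\,\LL\phi'-q^2\LL h+2h(q')^2=\frac{2k-2\theta(2-\theta)}{r^2}\,hq^2 .
\]
The ground-state representation with the positive function $|h|q^2$ now gives, on these sectors,
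\[
Q(f,f)\ge\int_\Omega\frac{2\theta(2-\theta)}{r^2}f^2\rho>0\qquad(f\ne0).\qedhere
\]
\end{proof}

\section{The energy of graphs over a self-shrinker}\label{sec:graphs}

Let $\vartheta(\xi)$ be a cutoff equal to $1$ near $\partial\Omega$ and supported in a thin collar of $\partial\Omega$. We take it radial when $\phi$ is a round cylinder. Put
\[
X=-\vartheta\,\frac{\nabla\phi}{|\nabla\phi|^2},\qquad Y=1-\vartheta,\qquad\text{so that}\qquad Y-X\cdot\nabla\phi=1 .
\]
For a function $f$ on $\overline D$ we write $|f|_1=|f|+|\nabla f|$, a pointwise quantity. If $|f|_1$ is uniformly small, then $\Phi(\xi,z)=(\xi+fX,z)$ is a diffeomorphism onto its image. We define the \emph{graph} $w_f$ by
\[
w_f\circ\Phi=\phi+fY,\qquad w_f=0\ \text{ outside }\Phi(D).
\]
A change of variables gives
\[
\FF(f):=F(w_f)=\int_DJ(\xi,f,\nabla f)\,\rho .
\]
The integrand $J$ is smooth in $\xi$ and analytic in $(f,\nabla f)$. Outside the collar it is a quadratic polynomial in $(f,\nabla f)$. By \eqref{firstvar}, $d\FF(0)=0$, and differentiating \eqref{firstvar} once more gives $d^2\FF(0)=2Q$. Hence
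\begin{align}
\FF(f)&=\FF(0)+Q(f,f)+\tfrac23\CC(f,f,f)+O\Big(\int|f|_1^4\rho\Big),\label{taylor0}\\
\tfrac12d\FF(f)[\psi]&=Q(f,\psi)+\CC(f,f,\psi)+O\Big(\int|f|_1^3|\psi|_1\rho\Big),\label{taylor1}
\end{align}
where $\CC$ is a symmetric trilinear form with $|\CC(f,g,\psi)|\le C\int|f|_1|g|_1|\psi|_1\rho$. We write $\mu(f)=\|d\FF(f)\|_{H^*}$.

\subsection{Round cylinders}

\begin{lemma}\label{lem:cubic}
We have $\CC(hp_A,hp_A,hp_{A'})=8\kappa\tr(A^2A')$. If $b\in\KK_{\rm rot}$, then $\CC(b,\cdot,\cdot)=0$ on $\KK\times\KK$.
\end{lemma}

\begin{proof}
Consider the dilations $\phi_\varrho(\xi)=\varrho\,\phi(\xi/\varrho)$. They satisfy the Bernoulli condition, and
\[
\partial_\varrho\phi_\varrho=2h(\xi/\varrho),\qquad \LL\phi_\varrho=(\varrho-\varrho^{-1})\,h(\xi/\varrho).
\]
Put $K(\varrho)=4\int_{\varrho\Omega}h(\xi/\varrho)^2\rho\,d\xi$. By \eqref{firstvar},
\[
\frac d{d\varrho}F(\phi_\varrho)=-(\varrho-\varrho^{-1})K(\varrho).
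\]
Write $K_0=K(1)=4\int_\Omega h^2\rho$ and $K_1=K'(1)=4\int_\Omega(k-\frac12r^2)h^2\rho$. By \eqref{moment}, $2K_0-K_1=4\kappa$.

Now let $\varrho=1+\epsilon\gamma(z)$ with $\gamma\in C_c^\infty(\RR^m)$. The function $\phi_{\varrho(z)}(\xi)$ has energy
\[
\int_{\RR^m}\big(F(\phi_\varrho)+K(\varrho)|\nabla\varrho|^2\big)\rho\,dz .
\]
It is the graph of a function $2\epsilon h\gamma+\epsilon^2h_2\gamma^2+O(\epsilon^3)$, where $h_2(\xi)$ is bounded in $C^1$. Comparing the coefficients of $\epsilon^3$ with \eqref{taylor0}, we get
\[
\tfrac23\CC(2h\gamma,2h\gamma,2h\gamma)+2Q(2h\gamma,h_2\gamma^2)=\int_{\RR^m}\Big(\tfrac13(K_0-2K_1)\gamma^3+K_1\gamma|\nabla\gamma|^2\Big)\rho .
\]
By approximation this identity also holds for $\gamma=p_A/2$. For that choice the term with $Q$ vanishes, and integration by parts gives $\int\gamma|\nabla\gamma|^2\rho=\frac12\int\gamma^3\rho$. Also $\int p_A^3\rho=64\tr A^3$. So the right-hand side equals $\frac16(2K_0-K_1)\cdot8\tr A^3=\frac{16}3\kappa\tr A^3$. The first claim follows by polarization.

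For $b\in\KK_{\rm rot}$, there is a family of rotated cylinders that are locally the graphs of functions $\epsilon b+\epsilon^2b_2+O(\epsilon^3)$, where $|b_2|_1$ has polynomial growth. They are critical points of $F$. So \eqref{taylor1} gives $Q(b_2,\psi)+\CC(b,b,\psi)=0$ for compactly supported $\psi$, and then for all $\psi\in H$. Hence $\CC(b,b',\psi)=0$ for $b,b'\in\KK_{\rm rot}$ and $\psi\in\KK$. Finally, $\CC(b,hp_A,hp_{A'})=0$ because $b$ is odd in $\xi$.
\end{proof}

To remove the rotations, fix a nonzero function $\zeta_0(|\xi|,|z|)\ge0$ in $C_c^\infty(D)$, supported outside the collar, and put $\psi_{ij}=\zeta_0\,z_j\partial_i\phi$.

\begin{lemma}\label{lem:static}
There is $\epsilon_0>0$ such that the following holds for compactly supported $f\in C^1(\overline D)$ with $|f|_1\le\epsilon_0$.
\begin{enumerate}
\item[(a)] If $f=f_0+g$, where $f_0$ is the $L^2(\rho)$-projection of $f$ on $\KK$, then $\|g\|_H\le C(\mu(f)+\|f_0\|^2)$.
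\item[(b)] If $\langle f,\psi_{ij}\rangle=0$ for all $i,j$, then $f=hp_A+g$ with
\[
|A|^2+\|g\|_H\le C\mu(f),\qquad |\FF(f)-\FF(0)|\le C\mu(f)^{3/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $H'$ be the $L^2(\rho)$-orthogonal complement of $\KK$ in $H$. In (b), let $H'$ consist of the functions orthogonal to all $\psi_{ij}$ and all $hp_{A'}$. By parity in $\xi$, this is also a complement of $\KK$, and $f=f_0+g$ with $f_0=hp_A$ and $g\in H'$. In both cases $\|f_0\|\le C\epsilon_0$. Write $\mu=\mu(f)$.

From $|f|_1^2\le|f|_1(|f_0|_1+|g|_1)$ we get the pointwise bound $|f|_1^2\le|f_0|_1^2+2\epsilon_0|g|_1$. With \eqref{fred} and \eqref{taylor1}, this gives
\[
\|g\|_H\le C\big(\mu+\big\||f|_1^2\big\|\big)\le C\big(\mu+\|f_0\|^2+\epsilon_0\|g\|_H\big).
\]
For small $\epsilon_0$ we conclude that
\begin{equation}\label{gest}
\|g\|_H+\big\||f|_1^2\big\|\le C(\mu+\|f_0\|^2),
\end{equation}
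which proves (a).

For (b), assume $A\neq0$ and apply \eqref{taylor1} with $\psi=hp_{A'}$, $A'=A^2/|A^2|$. Then $Q(f,\psi)=0$, and
\[
|\CC(f,f,\psi)-\CC(f_0,f_0,\psi)|\le C\int(|f|_1+|f_0|_1)\,|g|_1|\psi|_1\,\rho\le C\epsilon_0\|g\|_H .
\]
The remainder in \eqref{taylor1} is at most $C\epsilon_0\||f|_1^2\|$. By Lemma \ref{lem:cubic} and \eqref{gest},
\[
8\kappa|A^2|\le C\mu+C\epsilon_0|A|^2 .
\]
Since $|A|^2\le C|A^2|$, we obtain $|A|^2\le C\mu$, so the left-hand side of \eqref{gest} is at most $C\mu$. Finally, $Q(f,f)=Q(g,g)$, and \eqref{taylor0} gives
\[
|\FF(f)-\FF(0)|\le C\|g\|_H^2+C\big\||f|_1^2\big\|^{3/2}\le C\mu^{3/2}.\qedhere
\]
\end{proof}

\subsection{Compactly supported profiles}

Here we use Simon's reduction to finite dimensions \cite{Si}.

\begin{lemma}\label{lem:compact}
In case \textup{(ii)} there are $\epsilon_0>0$ and $\beta\in(0,\frac12]$ such that $|\FF(f)-\FF(0)|\le C\mu(f)^{1+\beta}$ whenever $f\in C^1(\overline D)$ and $|f|_1\le\epsilon_0$.
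\end{lemma}

\begin{proof}
Let $\pi$ be the $L^2(\rho)$-projection on $\KK$. The interior and boundary Euler--Lagrange operators of $\FF$ define an analytic map from a neighborhood of $0$ in $C^{2,1/2}(\overline D)$ to $C^{1/2}(\overline D)\times C^{1,1/2}(\partial D)$. Its derivative at $0$ is the self-adjoint Robin problem of Section \ref{sec:spec}. By the analytic implicit function theorem, for small $a\in\KK$ there are $f_a$ and $\omega(a)\in\KK$, analytic in $a$ and zero at $a=0$, such that
\[
\pi f_a=a,\qquad d\FF(f_a)=\langle\omega(a),\cdot\rangle .
\]
The analytic function $G(a)=\FF(f_a)$ has gradient $\omega(a)$. \L ojasiewicz's inequality \cite{Loj} gives $|G(a)-G(0)|\le C\|\omega(a)\|^{1+\beta}$ for some $\beta\in(0,\frac12]$.

Given $f$, take $a=\pi f$ and $g=f-f_a$, so that $\pi g=0$. Then
\[
\|d\FF(f)-d\FF(f_a)-2Q(g,\cdot)\|_{H^*}\le C\epsilon_0\|g\|_H .
\]
Testing with functions orthogonal to $\KK$ and using \eqref{fred}, we get $\|g\|_H\le C\mu(f)$. It follows that $\|\omega(a)\|\le C\mu(f)$. Since $d\FF(f_a)[g]=0$, we also have $|\FF(f)-G(a)|\le C\mu(f)^2$. The lemma follows.
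\end{proof}

\section{A \L ojasiewicz inequality along the flow}\label{sec:loj}

Fix $r_1\ge4k+4$ such that the collar lies in $\{r<r_1/2\}$. Put $N=\{r<r_1\}$ if $\Omega$ is bounded, and $N=\RR^n$ otherwise. Let $\zeta_R$ be a radial cutoff, equal to $1$ on $B_{R-2}$, supported in $B_{R-1}$, and given by a fixed function of $|y|-R$.

We say that $v(s)$ is \emph{graphical in $B_R$} if $v(s)=w_f$ in $N\cap B_R$ for a smooth function $f$ on $\overline D\cap B_{R+1}$ with $|f|_1\le\epsilon$. Here $\epsilon$ is fixed so small that $|\zeta_Rf|_1\le\epsilon_0$. Nothing is required of $v$ outside $N$.

\begin{lemma}[Extension]\label{lem:ext}
There are $\eta,\lambda,R_0>0$ such that, if $R\ge R_0$ and $|v-\phi|\le2\eta$ on $[s-1,s]\times B_R$, then $v(s)$ is graphical in $B_{(1+3\lambda)R}$.
\end{lemma}

\begin{proof}
Rescale $u$ so that the time $s$ corresponds to $t=-1$, and put $U=\sqrt{-t}\,\phi(x/\sqrt{-t})$. Then $|u-U|\le4\eta$ for $-2\le t\le-1$ and $|x|\le R\sqrt{-t}$. For $t\ge-1-8\lambda$, we compare with the time $-1-8\lambda$ using \eqref{holder}. This gives
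\[
|u-U|\le4\eta+C\sqrt\lambda\quad\text{on }[-2,-1]\times B_{R\sqrt{1+8\lambda}} .
\]
For small $\lambda$, the distance from $B_{(1+3\lambda)R+2}$ to the boundary of this ball tends to infinity with $R$.

Extend $\phi|_D$ smoothly across $\partial D$, and let $\epsilon'>0$. We claim that, if $\eta,\lambda$ are small and then $R_0$ is large, every point of $B_{(1+3\lambda)R+2}\cap\{r\le r_1+1\}$ where $u(-1,\cdot)>0$ lies within $\epsilon'$ of $D$ and satisfies $|\nabla u-\nabla\phi|\le\epsilon'$. Otherwise, translating a sequence of counterexamples in $z$ contradicts Proposition \ref{prop:reg}. For the exterior profile the gradient bound also holds where $r>r_1$, because there $u$ is positive and $u-U$ is a small caloric function.

The segments $\tau\mapsto(\xi+\tau X,z,\phi+\tau Y)$ are uniformly transversal to the graph of $\phi$, and they foliate a neighborhood of it in the closed upper half-space. If $\epsilon'$ is small, each of them crosses the closure of the positive part of the graph of $u(-1,\cdot)$ exactly once, at a parameter $\tau=f(\xi,z)$. The implicit function theorem shows that $f$ is smooth and $|f|_1\le\epsilon$.
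\end{proof}

The next lemma accounts for the part of $v$ that is not graphical. Let
\[
\tau(R)=\int_{|y|\ge R-4}(1+|y|)^8\rho .
\]

\begin{lemma}[Truncation]\label{lem:trunc}
Let $v(s)$ be graphical in $B_R$, with $R\ge 2r_1$, and put $\hat f=\zeta_Rf$. Then
\[
\mu(\hat f)^2+\|v-w_{\hat f}\|^2+|F(v)-\FF(\hat f)|\le C\big(\|v_s\|^2+\tau(R)\big).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be supported in $\overline D\cap B_{R-1}$. Since $v$ satisfies the Bernoulli condition, \eqref{firstvar} gives
\begin{equation}\label{EL}
d\FF(f)[\psi]=-2\int_D(v_s\circ\Phi)\,\psi\,\big(1+O(|f|_1)\big)\rho .
\end{equation}
Split a general test function as $\zeta_{R-1}\psi+(1-\zeta_{R-1})\psi$. Apply \eqref{EL} to the first part, and use that the first derivatives of $J$ are $O(1+|y|)$ for the second. This bounds $\mu(\hat f)$.

We have $v=w_{\hat f}$ in $N\cap B_{R-3}$, and both functions grow at most linearly. So the other two estimates are immediate when $N=\RR^n$. Let $\Omega$ be bounded, and put
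\[
P=\{v>0\}\cap\{r\ge r_1\},\qquad \Gamma=\partial\{v>0\}\cap\{r\ge r_1\},\qquad \varphi=r-1 .
\]
Since $v=0$ on $\{r_1-1\le r\le r_1\}\cap B_R$, we have $|\nabla v|^2+1+v^2\le C\varphi^2$ on $P\cap B_R$. It therefore suffices to prove
\begin{equation}\label{outer}
\int_P\varphi^2\zeta_R\,\rho\le C\big(\|v_s\|^2+\tau(R)\big).
\end{equation}
For $r\ge r_1$ we have
\[
\LL\varphi=\frac{k-1}r-\frac12\le0,\qquad
\frac1\rho\divg\Big(\rho\,\varphi\,\frac\xi r\Big)\le k-\frac12\varphi^2\le-\frac14\varphi^2 .
\]
The first inequality, Green's identity and the Bernoulli condition give
\[
\int_\Gamma\varphi\zeta_R\,\rho=\int_P\big(v\,\LL(\varphi\zeta_R)-\varphi\zeta_R\,v_s\big)\rho\le\int_P\varphi\zeta_R|v_s|\,\rho+C\tau(R).
\]
The second inequality and the divergence theorem on $P$ give
\[
\frac14\int_P\varphi^2\zeta_R\,\rho\le\int_\Gamma\varphi\zeta_R\,\rho+C\tau(R).
\]
Combining the two and using $\varphi|v_s|\le\frac18\varphi^2+2v_s^2$, we obtain \eqref{outer}.
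\end{proof}

From now on we put $\beta=\frac12$ for round cylinders. For $\delta\in(0,1)$, let $R_\delta=\sqrt{8\log(1/\delta)}$.

\begin{proposition}\label{prop:loj}
There is $\delta_1>0$ such that the following holds. Let $I=[s_0-1,s_0+1]$ and $0<\delta\le\delta_1$, and suppose that
\[
\|v(s_0)-\phi\|\le\delta_1,\qquad F(v(s_0-1))-F(v(s_0+1))\le\delta^2 .
\]
Then
\[
|F(v(s))-F(\phi)|\le C\delta^{1+\beta}\qquad\text{for all }s\in I .
\]
If $\phi$ is a round cylinder, there is also a rotation $O$, with $|O-\mathrm{Id}|\le C(\|v(s_0)-\phi\|+\delta)$, such that $|v\circ O-\phi|\le\eta$ on $I\times B_{R_\delta-5}$.
\end{proposition}

\begin{proof}
By \eqref{mono}, $\|v(s)-v(s')\|\le\delta$ for all $s,s'\in I$, and there is $s_*\in[s_0,s_0+1]$ with $\|v_s(s_*)\|\le\delta$. It suffices to estimate the energy at $s_*$.

In case (ii), \eqref{interp} and Lemma \ref{lem:ext} show that $v(s_*)=w_f$ in the bounded set $N$ when $\delta_1$ is small. So $v(s_*)$ is graphical in every ball. The claim follows from Lemma \ref{lem:trunc} with $R\to\infty$ and Lemma \ref{lem:compact}. Now let $\phi$ be a round cylinder.

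{\bf Step 1. Choice of the axis.}
The numbers $\langle w\circ O-\phi,\psi_{ij}\rangle$ depend smoothly on the rotation $O$ and on $w\in L^2(\rho)$. At $(\mathrm{Id},\phi)$, their derivative along the rotations of the $(\xi_i,z_j)$-planes is invertible. So there is $O$, of the stated size, for which they all vanish when $w=v(s_*)$. We replace $v$ by $v\circ O$. On the support of $\zeta_0$, a graph function of $v(s_*)$ equals $v(s_*)-\phi$. Hence Lemma \ref{lem:static}(b) applies to its truncations.

{\bf Step 2. Improvement.}
Let $\mathcal P(R)$ be the statement that $|v-\phi|\le\eta$ on $I\times B_R$. We claim that there is $R_1$, independent of $\delta_1$, such that $\mathcal P(R)$ implies $\mathcal P(R+1)$ whenever $R_1\le R\le R_\delta-5$.

By Lemma \ref{lem:ext}, $v(s_*)$ is graphical in $B_{R'}$ with $R'=(1+3\lambda)R$. For large $R$ we have $R'\ge R+10$ and $\tau(R')\le e^{-(1+\lambda)R^2/4}$. Put
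\[
\mu_R=\delta+e^{-(1+\lambda)R^2/8},\qquad \hat f=\zeta_{R'}f .
\]
Lemmas \ref{lem:trunc} and \ref{lem:static}(b) give $\hat f=hp_A+g$ with
\begin{equation}\label{improve}
|A|^2+\|g\|_H+\|v(s_*)-w_{\hat f}\|\le C\mu_R,\qquad |F(v(s_*))-F(\phi)|\le C\mu_R^{3/2}.
\end{equation}
Since $h$ is bounded, for $y\in D\cap B_{R+2}$ we get
\[
\|\hat f\|_{L^2(D\cap B_1(y))}\le C\big(R^2\mu_R^{1/2}+e^{(R+3)^2/8}\mu_R\big).
\]
We have $\delta\le e^{-(R+5)^2/8}$, so both terms on the right tend to zero as $R\to\infty$, uniformly in $\delta$. By \eqref{interp}, $\hat f$ is then as small as we wish on $D\cap B_{R+2}$, and so is $w_{\hat f}-\phi$ on $B_{R+1}$. The Lipschitz functions $v(s)-w_{\hat f}$, $s\in I$, have norm at most $C\mu_R$. By \eqref{interp} again, they too are as small as we wish on $B_{R+1}$. This proves the claim.

{\bf Step 3. Conclusion.}
With $R_1$ fixed, choose $\delta_1$ so small that $\mathcal P(R_1)$ holds and $R_\delta\ge R_1+5$. By induction, $\mathcal P(R)$ holds for $R=R_\delta-5$. For this $R$ and small $\delta_1$ we have $\mu_R\le2\delta$, and \eqref{improve} gives the energy estimate.
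\end{proof}

\section{Applications: uniqueness, asymptotics and the singular set}\label{sec:appl}

\subsection{Proof of Theorem \ref{thm:unique}}

Put $E(s)=F(v(s))-F(\phi)$.

\begin{lemma}\label{lem:length}
There is $\delta_2>0$ such that, if $\|v(s_0)-\phi\|\le\delta_2$ and $0\le E\le\delta_2$ on $[s_0-1,\infty)$, then $\int_{s_0}^\infty\|v_s\|\,ds<\infty$. If $\phi$ is a round cylinder, then for $s>s_0$
\begin{equation}\label{rates}
E(s)\le C(s-s_0)^{-3},\qquad\int_s^\infty\|v_s\|\le C(s-s_0)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $E_j=E(s_0+j)$, $d_j=(E_{j-1}-E_{j+1})^{1/2}$ and $\alpha=\beta/(1+\beta)$. As long as $\|v(s_0+j)-\phi\|\le\delta_1$, Proposition \ref{prop:loj} gives $E_{j-1}\le Cd_j^{1+\beta}$; if $d_j=0$, let $\delta\to0$ there. By concavity, when $d_j>0$,
\[
E_{j-1}^\alpha-E_{j+1}^\alpha\ge\alpha E_{j-1}^{\alpha-1}d_j^2\ge c\,d_j\ge c\int_{s_0+j}^{s_0+j+1}\|v_s\| .
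\]
The inequality between the outer terms is trivial when $d_j=0$. Summing in $j$, we see that $v$ moves by at most $C\delta_2^\alpha$. So for small $\delta_2$ it never leaves the $\delta_1$-neighborhood of $\phi$, and $\int_{s_0+j}^\infty\|v_s\|\le CE_{j-1}^\alpha$ for all $j\ge0$.

For a round cylinder, $\alpha=\frac13$ and $d_j^2\ge cE_{j-1}^{4/3}$. Hence $E_{j+1}^{-1/3}-E_{j-1}^{-1/3}\ge c$ while $E_{j+1}>0$. This gives \eqref{rates}.
\end{proof}

Under the hypothesis of the theorem, $v(s_j,0)$ is bounded, so $u(0,0)=0$. By \eqref{holder}, $v\le C(1+|y|)$. Thus $F(v(s))$ is bounded below and converges, and $\|v(s_j)-\phi\|\to0$. Proposition \ref{prop:loj} at the times $s_j$ shows that $E(s)\downarrow0$. So Lemma \ref{lem:length} applies with $s_0=s_j$ for large $j$. Therefore $v(s)$ converges in $L^2(\rho)$, necessarily to $\phi$, and with the stated rate in case (i). By \eqref{interp} the convergence is locally uniform. \qed

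\subsection{Proof of Theorem \ref{thm:normal}}

{\bf Step 1. Decomposition.}
By \eqref{rates}, Proposition \ref{prop:loj} applies at every large time $s$ with $\delta=Cs^{-3/2}$, and $|O-\mathrm{Id}|\le C/s$. Put $R=R(s)=\sqrt{11\log s}$, which is less than $R_\delta-5$ for large $s$. Then $|v-\phi|\le2\eta$ on $[s-1,s]\times B_R$, so $v(s)$ is graphical in $B_R$ by Lemma \ref{lem:ext}. Moreover $\tau(R)\le s^{-5/2}$. Write
\[
\hat f=\zeta_Rf=f_0+g,\qquad f_0=hp_A+b,\quad b\in\KK_{\rm rot},
\]
where $f_0$ is the $L^2(\rho)$-projection of $\hat f$ on $\KK$. Differentiating $v\circ\Phi=\phi+fY$ in $s$ gives
\begin{equation}\label{fs}
v_s\circ\Phi=f_s\,\big(1+O(|f|_1)\big).
\end{equation}
Thus $\|\partial_sf_0\|\le C(\|v_s\|+s^{-5/2})$. Since $f_0\to0$, \eqref{rates} and Lemmas \ref{lem:static}(a) and \ref{lem:trunc} give
\begin{equation}\label{sizes}
\|f_0\|\le C/s,\qquad\|g\|_H\le C\big(\|v_s\|+s^{-5/4}\big).
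\end{equation}

{\bf Step 2. The equation for the neutral modes.}
Let $\psi\in\KK$ have norm one, so that $|\psi|_1\le CR^2$ on $B_R$. By \eqref{EL} and \eqref{fs},
\[
\frac d{ds}\langle\hat f,\psi\rangle=-\tfrac12d\FF(\hat f)[\psi]+O\Big(R^2\|v_s\|\big(\|\hat f\|_H+s^{-5/4}\big)+s^{-5/2}\Big).
\]
We have $|\hat f|_1^3\le C(|f_0|_1^3+|g|_1^2)$ pointwise, and $g=-f_0$ outside $B_R$. So \eqref{taylor1} gives
\[
\tfrac12d\FF(\hat f)[\psi]=\CC(f_0,f_0,\psi)+O\Big(\|f_0\|^3+R^2\big(\|f_0\|\,\|g\|_H+\|g\|_H^2\big)+s^{-5/2}\Big).
\]
By \eqref{sizes}, all the errors are bounded by a multiple of
\[
e(s)=\big(s^{-1}\|v_s\|+\|v_s\|^2+s^{-9/4}\big)\log s .
\]
Summing over dyadic intervals and using \eqref{mono} and \eqref{rates}, we find $\int_s^\infty s'e(s')\,ds'\le Cs^{-1/5}$. Since $\int p_Ap_{A'}\rho=8\tr(AA')$, Lemma \ref{lem:cubic} yields
\[
\dot A=-c_\phi^{-1}A^2+O(e),\qquad\dot b=O(e).
\]
In particular $\|b\|\le Cs^{-6/5}$.

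{\bf Step 3. Convergence of $sA$.}
The matrix $B=sA/c_\phi$ is bounded. In the variable $\sigma=\log s$ it satisfies
\[
B'=B-B^2+\mathcal E,\qquad\int^\infty|\mathcal E|\,d\sigma<\infty .
\]
The derivative of $\tr(\frac12B^2-\frac13B^3)$ is $|B-B^2|^2$ plus an integrable term. Hence $|B-B^2|^2$ is integrable. Being uniformly continuous, it tends to zero, so the spectrum of $B$ approaches $\{0,1\}$.

The spectral projection of $B$ for the eigenvalues near $1$ is a smooth function of $B$. Its derivative in the direction $B-B^2$ vanishes, because this matrix is a polynomial in $B$. So its derivative in $\sigma$ is $O(|\mathcal E|)$, and it converges to an orthogonal projection $\Pi$. Therefore $sA\to c_\phi\Pi$.

{\bf Step 4. Return to $v$.}
On compact subsets of $D$ we have $v\to\phi$ in $C^1$, and therefore $v-\phi=(1+o(1))f$. Each interval $[s,s+1]$ contains a time $s_*$ with $\|v_s(s_*)\|\le Cs^{-3/2}$. At that time $\|g\|_H\le Cs^{-5/4}$. Also $\|v(s)-v(s_*)\|+|A(s)-A(s_*)|\le Cs^{-3/2}$. It follows that
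\begin{equation}\label{expansion}
s\,(v(s)-\phi)-h\,p_{sA(s)}\longrightarrow0\quad\text{in }L^2_{\rm loc}(D),\qquad|sA(s)|\le C .
\end{equation}
Together with Step 3, this proves the theorem in $L^2_{\rm loc}(D)$. The function $W=s(v-\phi)-c_\phi hp_\Pi$ solves $W_s=\LL W+(v-\phi)$ on compact subsets of $D$, so interior estimates give smooth convergence. \qed

\subsection{Proof of Theorem \ref{thm:set}}

For $x\in S_\phi$, let $\phi_x$ be the limit of $v^x$ and $V_x$ its axis. We may assume that $\phi_{x_0}=\phi$. Choose $s_0$ so that $v^{x_0}$ satisfies the hypotheses of Lemma \ref{lem:length} with $\delta_2/2$ in place of $\delta_2$. We have
\begin{equation}\label{shift}
v^{x'}(s,y)=v^x\big(s,y+e^{s/2}(x'-x)\big),
\end{equation}
and $F(v^x(s))\downarrow F(\phi)$ for all $x\in S_\phi$. So the hypotheses of Lemma \ref{lem:length} hold, with the same $s_0$, for all $x\in S_\phi$ near $x_0$. For these $x$ the estimates \eqref{rates} are uniform, and in particular
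\[
\|v^x(s)-\phi_x\|\le C/(s-s_0).
\]

Let $x\ne x'$ be two such points. Use \eqref{shift} with $e^{-s/2}=|x'-x|$, and put $\omega=(x'-x)/|x'-x|$. Then $\phi_{x'}-\phi_x(\cdot+\omega)\to0$ locally uniformly as $|x'-x|\to0$, uniformly in $x$ and $x'$. A translated round cylinder determines its affine axis. By compactness, the distance from $\omega$ to $V_x$ and the distance between $V_x$ and $V_{x'}$ tend to zero uniformly as $|x'-x|\to0$.

If $m=0$, this means that $x_0$ is isolated. Otherwise, near $x_0$ the set $S_\phi$ is the graph of a map defined on a subset of $V_{x_0}$, and the spaces $V_x$ are graphs of linear maps. These data satisfy Whitney's first-order compatibility condition uniformly, so they extend to the closure of the subset. Whitney's extension theorem \cite{Whi} gives the required $C^1$ submanifold.

Finally, let $x_j\to x_0$ in $S_\phi$, and suppose that $\omega_j=(x_j-x_0)/|x_j-x_0|\to\omega$. Then $\omega\in V_{x_0}=\RR^m$. The proof of \eqref{expansion} used only \eqref{rates}, so \eqref{expansion} holds uniformly at the points $x_j$. Put $s_j=-2\log|x_j-x_0|$. By \eqref{shift} and Theorem \ref{thm:normal}, along a subsequence and for some symmetric matrix $A_\infty$,
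\[
s_j\big(\phi_{x_j}-\phi(\cdot+\omega_j)\big)\longrightarrow h\,\big(c_\phi\,p_\Pi(z+\omega)-p_{A_\infty}(z)\big)\quad\text{in }L^2_{\rm loc}(D).
\]
Both cylinders on the left belong to the finite-dimensional manifold of rigid motions of $\phi$, and both converge to $\phi$. So the limit is tangent to that manifold at $\phi$. It is thus a combination of the functions $\partial_i\phi$ and $z_l\partial_i\phi$, which are odd in $\xi$. The right-hand side is even in $\xi$, so it vanishes. Its part linear in $z$ is $2c_\phi h\,\Pi\omega\cdot z$, and therefore $\Pi\omega=0$. \qed

\end{document}
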